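\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linktoc=page]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Pro}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{cor}[Theo]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[Theo]{Definition}
\newtheorem{exam}[Theo]{Example}
\newtheorem{nota}[Theo]{Notation}
\newtheorem{conv}[Theo]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[Theo]{Remark}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\m{{\mathfrak m}}
\def\bF{\overline{F}}
\def\td{\widetilde{d}}
\def\I{\mathrm{I}}
\def\II{\mathrm{II}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\dt}{\operatorname{dimtot}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
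\newcommand{\ch}{\operatorname{ch}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[The Hasse--Arf theorem for imperfect residue fields]{The Hasse--Arf theorem for imperfect residue fields: integrality and divisibility of Swan conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse--Arf theorem for the logarithmic ramification filtration of Abbes and Saito: over any complete discretely valued field of residue characteristic $p>0$, the Swan conductor of a Galois representation is an integer. After the work of Xiao, the open case was that of mixed characteristic $(0,2)$. We then sharpen the theorem for every $p$, in equal as well as in mixed characteristic. A representation splits canonically into two summands. The Swan conductor of the first is a classical Swan conductor, and that of the second is divisible by $p$. In particular, a Swan conductor prime to $p$ forces $p$ to divide the ramification index. The proofs rest on an exact formula for the non-logarithmic slopes after tame base change.
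\end{abstract}
\maketitle

\section{Introduction}

The wild ramification of a Galois representation of a local field is measured by its Swan conductor. By definition this is a sum of rational numbers, the slopes. When the residue field is perfect, the Hasse--Arf theorem, in the form given to it by Artin, says that the sum is an integer. Imperfect residue fields appear as soon as one studies a sheaf along a divisor of a scheme of dimension at least two. For such fields K.~Kato \cite{Kat89} defined the conductor of a character. A.~Abbes and T.~Saito \cite{AS02,AS03} then constructed two filtrations of the Galois group, a logarithmic one and a non-logarithmic one, and asked whether the resulting conductors are integers.

In equal characteristic, L.~Xiao \cite{Xia10} answered this question by a comparison with the conductors that K.~S.~Kedlaya \cite{Ked07} had defined through $p$-adic differential equations. In mixed characteristic, Xiao \cite{Xia12} proved integrality with two exceptions. The first was the non-logarithmic conductor over an absolutely unramified field. It was removed by Saito \cite{Sai23}, by a reduction to perfect residue fields of the kind proposed by J.~Borger \cite{Bor04}. The second was the Swan conductor for $p=2$. There Xiao obtained only that it lies in $\frac12\ZZ$, and left open whether it can fail to be an integer. Its integrality was later proved by S.~Hattori \cite{Hat14} when the ramification is small compared with the absolute ramification index, and by Kato and Saito \cite{KS19} for characters.

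We first introduce some notation. Let $K$ be a complete discretely valued field, with uniformizer $\pi$ and residue field $F$ of characteristic $p>0$. Let $G_K$ be its absolute Galois group and $P_K$ the wild inertia subgroup. Representations are finite dimensional, have open kernel, and have coefficients in an algebraically closed field $\Lambda$ of characteristic different from $p$. A simple $P_K$-module $W$ has a logarithmic slope $r(W)$ and a non-logarithmic slope $s(W)$, and $r(W)\leq s(W)\leq r(W)+1$. If a representation $V$ of $G_K$ restricts to $P_K$ as a sum $\bigoplus_i W_i$ of simple modules, its Swan conductor and its total dimension are
\begin{equation}\label{eq:def}
\Sw_K(V)=\sum_i r(W_i)\dim W_i,\qquad \dt_K(V)=\sum_i s(W_i)\dim W_i.
\end{equation}

We address three questions:
\begin{itemize}
\item Is $\Sw_K(V)$ an integer in all cases?
\item How exactly are the two kinds of slopes related?
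\item Does an imperfect residue field impose arithmetic constraints on $\Sw_K(V)$ beyond integrality?
\end{itemize}
The answer to the first is the following.

\begin{Theo}[Theorem~\ref{th:int}]\label{th:A}
For every $K$ and every representation $V$ of $G_K$, the Swan conductor $\Sw_K(V)$ is an integer.
\end{Theo}

To discuss the other two, we extend a terminology that is customary for characters. A simple $P_K$-module $W$ is {\it of type} I if $s(W)=r(W)+1$, and {\it of type} II otherwise. Collecting the simple constituents according to their type gives a $G_K$-stable decomposition
\begin{equation}\label{eq:dec}
V=V_\I\oplus V_\II.
\end{equation}

\begin{exam}\label{ex:intro}
Let $k$ be algebraically closed of characteristic $p$, let $K=k(b)(\!(\pi)\!)$, and let $\chi$ be the character attached to the equation $y^p-y=b\pi^{-n}$, with $n\geq 1$. Then $r(\chi)=n$. If $p\nmid n$, we have $s(\chi)=n+1$ and $\chi$ is of type I. If $p\mid n$, we have $s(\chi)=n$ and $\chi$ is of type II. In higher rank the picture is less simple. The difference $s-r$ can lie strictly between $0$ and $1$, and a slope of type II can have any power of $p$ as its denominator (Examples~\ref{ex:tame} and~\ref{ex:wild}).
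\end{exam}

For $e$ prime to $p$, put $K_e=K(\pi^{1/e})$. Then $P_{K_e}=P_K$, and we write $s_e(W)$ for the non-logarithmic slope of $W$ over $K_e$. Fix any extension $K^\flat$ of $K$ with ramification index one and perfect residue field, and let $r^\flat(W)$ be the largest classical slope of $W$ over $K^\flat$.

\begin{Theo}[Theorem~\ref{th:max}, Corollary~\ref{cor:formula}]\label{th:B}
For every simple $P_K$-module $W$ and every $e$ prime to $p$, we have
\[
s_e(W)=\max\bigl(e\,r^\flat(W)+1,\ e\,r(W)\bigr).
\]
If $V$ is a representation of $G_K$ and $e\geq\dim V$, then
\[
\dt_{K_e}(V)=e\,\Sw_K(V)+\dim V_\I.
\]
\end{Theo}

The idea of reaching the Swan conductor through the fields $K_e$ is Xiao's. In \cite[Introduction, Step IV]{Xia12} he describes an expected dichotomy, according to whether the direction of the uniformizer dominates, and notes that two coprime values of $e$ would then give integrality. Theorem~\ref{th:B} is an exact form of that dichotomy. We derive it from the characteristic form of \cite{Sai23}, and with this tool Theorem~\ref{th:A} follows quickly. The third question takes more work.

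\begin{Theo}[Theorems~\ref{th:int} and~\ref{th:div}]\label{th:C}
For every representation $V$ of $G_K$, we have
\[
\Sw_K(V_\I)=\Sw_{K^\flat}(V_\I)\qquad\text{and}\qquad \Sw_K(V_\II)\in p\ZZ.
\]
\end{Theo}

For characters, the divisibility follows from Kato's theory, and we use that case. In higher rank it is, as far as we know, new for every $p$, even in equal characteristic. The modulus $p$ cannot be replaced by $p^2$, however divisible by $p$ the dimension may be (Example~\ref{ex:wild}).

Here are two consequences. If $V$ is irreducible and $p\nmid\Sw_K(V)$, then no extension of ramification index one changes the Swan conductor of $V$. If $L/K$ is a finite Galois extension whose ramification index is prime to $p$, then every representation of $\Gal(L/K)$ has a Swan conductor divisible by $p$.

We prove the divisibility by induction on the dimension, writing a simple module as $W=\Ind_M^KU$ with $M/K$ cyclic of degree $p$. The difficult case is when $M/K$ has an inseparable residue extension, because the conductor of $W$ is then not given by the usual induction formula. We perturb the equation of $M$ by $\pi$ and obtain a second cyclic extension. Over the compositum of the two, $U$ is of type II and an exact formula holds. We check this on two extensions of the compositum with perfect residue fields, which play the role of two curves with different tangent directions.

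Section~\ref{sec:prel} collects the results that we use. Section~\ref{sec:var} studies the slopes under base change. In Section~\ref{sec:main} we prove the integrality and then the divisibility. Section~\ref{sec:app} gives the consequences just mentioned, the existence of a projective Swan module, and examples.

\tableofcontents

\section{Preliminaries}\label{sec:prel}

All valued fields are complete and discretely valued, with residue characteristic $p$. For such a field $K$, we denote by $\cO_K$ its valuation ring, by $\m_K$ the maximal ideal, and by $v_K$ the normalized valuation, extended to a separable closure $\overline K$. The residue field $\bF$ of $\overline K$ is an algebraic closure of $F$.

An {\it extension} $K'/K$ is given by an injective local morphism $\cO_K\to\cO_{K'}$. It need not be algebraic. Its {\it index} is its ramification index, and we write $F'$ for the residue field of $K'$. We always fix compatible separable closures, which gives a morphism $G_{K'}\to G_K$ sending $P_{K'}$ into $P_K$.

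\begin{Defi}
A {\it residual perfection} of $K$ is an extension of index one with perfect residue field.
\end{Defi}

\begin{rem}\label{rem:roots}
Let $(b_j)_{j\in J}$ be a lift to $\cO_K$ of a $p$-basis of $F$, and let $J'\subset J$. Adjoin compatible $p$-power roots of the $b_j$ with $j\in J'$, and complete. The result is an extension of index one, whose residue field has the $p$-basis $(\bar b_j)_{j\notin J'}$. For $J'=J$ it is a residual perfection.
\end{rem}

\subsection{The ramification filtrations}

Let $(G_K^a)$ and $(G^a_{K,\log})$, for rational $a>0$, be the two filtrations of Abbes and Saito. They are decreasing and consist of closed normal subgroups. On each finite quotient they are left continuous, with finitely many jumps, all rational. We write $G_K^{a+}$ for the closure of $\bigcup_{a'>a}G_K^{a'}$, and define $G^{a+}_{K,\log}$ in the same way.

\begin{Pro}[{\cite[Propositions 3.7 and 3.15]{AS02}}]\label{pro:AS}
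Let $a>0$.
\begin{enumerate}
\item We have $G_K^{1+}=G^{0+}_{K,\log}=P_K$ and $G_K^{a+1}\subset G^a_{K,\log}\subset G_K^a$.
\item If $K'/K$ is finite and tamely ramified of index $e$, then $G^{ea}_{K',\log}=G^a_{K,\log}$. If it is unramified, then also $G^a_{K'}=G^a_K$.
\item If $F$ is perfect, then $G_K^{a+1}=G^a_{K,\log}$, and this is the classical ramification group with upper number $a$.
\end{enumerate}
\end{Pro}

\begin{Defi}
Let $W$ be a non-trivial simple $P_K$-module. Its {\it slope} $s(W)$ is the number $s>1$ such that $G_K^s$ acts non-trivially on $W$ and $G_K^{s+}$ acts trivially. Its {\it logarithmic slope} $r(W)>0$ is defined likewise with the logarithmic filtration. For the trivial module we put $s=1$ and $r=0$.
\end{Defi}

The conductors \eqref{eq:def} are additive in exact sequences. The decomposition \eqref{eq:dec} is $G_K$-stable because the ramification groups are normal. For an extension $K'/K$, the {\it constituents over $K'$} of a representation are the simple summands of its restriction to $P_{K'}$.

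\begin{nota}
For $e$ prime to $p$, we put $K_e=K(\pi^{1/e})$ and denote by $s_e(W)$ the slope of $W$ as a $P_{K_e}$-module.
\end{nota}

By Proposition~\ref{pro:AS}, we have
\begin{equation}\label{eq:ineq}
e\,r(W)\leq s_e(W)\leq e\,r(W)+1.
\end{equation}

We need the following classical facts.

\begin{Pro}[{\cite[Chapters IV and VI]{Ser68}, \cite[Chapter 19]{Ser77}}]\label{pro:class}
Let $E$ have a perfect residue field.
\begin{enumerate}
\item The Swan conductor of every representation of $G_E$ is an integer.
\item Let $E'/E$ be cyclic of degree $p$ and of index $p$, with uniformizer $z$. Define $i$ by $v_{E'}(\sigma z-z)=i+1$ for $\sigma\ne1$. Then the non-trivial characters of $\Gal(E'/E)$ have logarithmic slope $i$. For $a\geq i$ we have
\[
G_{E',\log}^{\psi(a)}=G_{E'}\cap G_{E,\log}^{a},\qquad\text{where }\psi(a)=pa-(p-1)i,
\]
and for every representation $U$ of $G_{E'}$ we have
\[
\Sw_E(\Ind_{E'}^EU)=\Sw_{E'}(U)+(p-1)\,i\dim U.
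\]
\end{enumerate}
\end{Pro}

\subsection{The cotangent space and the characteristic form}

Following \cite[Section 1.1]{Sai23}, we put $H_K=H_1(L_{\bF/\cO_K})$, where $L$ denotes the cotangent complex. This $\bF$-vector space sits in an exact sequence
\begin{equation}\label{eq:seq}
0\to N_K\to H_K\to\Omega^1_F\otimes_F\bF\to0,\qquad N_K=\m_K/\m_K^2\otimes_F\bF.
\end{equation}
We write $[w]\in N_K$ for the class of $w\in\m_K$. By {\it loc.\ cit.}, there is a map $\td:\cO_K\to H_K$ such that $\td u$ lifts $d\bar u$, and such that
\begin{equation}\label{eq:rules}
\td(u+w)=\td u+[w]\quad\text{and}\quad\td(u^p)=0\qquad\text{for }u\in\cO_K,\ w\in\m_K.
\end{equation}
An extension $K'/K$ induces a linear map $h_{K'/K}:H_K\to H_{K'}$, compatible with \eqref{eq:seq} and with $\td$.

For $s\in\QQ$, let $\m^s/\m^{s+}$ be the quotient of $\{x\in\overline K;\ v_K(x)\geq s\}$ by $\{x\in\overline K;\ v_K(x)>s\}$. It is a line over $\bF$.

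\begin{Theo}[{Saito, \cite[Proposition 1.1.12, Section 4, (4.19) and (4.20)]{Sai23}}]\label{th:saito}
Let $L/K$ be a finite Galois extension with group $G$, and let $s>1$. For an extension $K'/K$, put $G'=\Gal(LK'/K')\subset G$.
\begin{enumerate}
\item There is a residual perfection $K'$ of $K$, independent of $L$ and $s$, such that $G'^s=G^s$.
\item The group $G^s/G^{s+}$ is an $\FF_p$-vector space, and there is a canonical injective morphism, the characteristic form,
\[
\ch:\Hom(G^s/G^{s+},\FF_p)\to\Hom_{\bF}(\m^s/\m^{s+},H_K).
\]
\item This morphism is functorial. Namely, let $K'/K$ have index $e$. Then $G'^{es}\subset G^s$ and $G'^{es+}\subset G^{s+}$. If $\chi'$ is the pull-back of $\chi$ to $G'^{es}/G'^{es+}$, then $\ch(\chi')$ is obtained from $h_{K'/K}\circ\ch(\chi)$ by extension of scalars.
\end{enumerate}
\end{Theo}

\begin{rem}\label{rem:saito}
Point (1) has two consequences. First, $\dt_K(V)=\Sw_{K'}(V)+\dim V$, so that $\dt_K(V)$ is an integer. Second, the wild inertia group acts trivially on $G^s/G^{s+}$ by conjugation, since it does so in the classical case \cite[Chapter IV, \S2]{Ser68}.
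\end{rem}

We identify $\FF_p$ with the group of $p$-th roots of unity of $\Lambda$. Let $W$ be a non-trivial simple $P_K$-module of slope $s$. By Remark~\ref{rem:saito} and Schur's lemma, $G_K^s$ acts on $W$ by a non-trivial character $\chi_W$ with values in $\FF_p$.

\begin{Defi}
The {\it characteristic line} $c(W)\subset H_K$ is the image of $\ch(\chi_W)$. A simple $P_K$-module is {\it conormal} if it is trivial or if its characteristic line is $N_K$.
\end{Defi}

\begin{Lem}\label{lem:bc}
Let $W$ be a non-trivial simple $P_K$-module, let $K'/K$ be an extension of index $e$, and let $W'$ be a constituent of $W$ over $K'$.
\begin{enumerate}
\item If $h_{K'/K}(c(W))\neq0$, then $s(W')=e\,s(W)$, and $c(W')$ is spanned by $h_{K'/K}(c(W))$.
\item If $h_{K'/K}(c(W))=0$, then $s(W')<e\,s(W)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Put $s=s(W)$. By Theorem~\ref{th:saito}(3), the group $G_{K'}^{es+}$ acts trivially on $W$, and $G_{K'}^{es}$ acts by the pull-back $\chi'$ of $\chi_W$. Since $\ch$ is injective and functorial, $\chi'$ is non-trivial if and only if $h_{K'/K}(c(W))\ne0$. In that case $\chi'=\chi_{W'}$.
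\end{proof}

\subsection{Characters}

The next statement is a known consequence of Kato's theory. We recall how it follows.

\begin{Pro}\label{pro:kato}
Let $\chi$ be a character of $G_K$. Then $n=\Sw_K(\chi)$ is an integer. If $p\nmid n$, then $\Sw_{K'}(\chi)=n$ for every residual perfection $K'$ of $K$.
\end{Pro}

\begin{proof}
By the main theorem of \cite{KS19}, $n$ equals the conductor defined in \cite{Kat89}, which is an integer. For $n\geq1$, Kato attaches to $\chi$ its refined Swan conductor
\[
\pi^{-n}(\alpha+\beta\,d\log\pi),\qquad(\alpha,\beta)\in\Omega^1_F\oplus F,\quad(\alpha,\beta)\neq(0,0).
\]
An extension of index one preserves the conductor when the image of $(\alpha,\beta)$ is non-zero. Moreover $d\beta=\pm n\alpha$. In characteristic zero this relation is proved in \cite[Section 2]{BN23}. In characteristic $p$ it holds because the refined Swan conductor is, up to sign, the leading term of the closed form $\sum_j a_j^{p^{m-j}-1}da_j$, for a suitable Witt vector $(a_0,\dots,a_m)$ \cite[\S3]{Kat89}. If $p\nmid n$, the relation forces $\beta\ne0$, and $\beta$ remains non-zero in $F'$.
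\end{proof}

\section{Variation of the slopes under base change}\label{sec:var}

\begin{conv}
In this section $W$ is a simple $P_K$-module. We fix a residual perfection $K^\flat$ of $K$, and we denote by $r^\flat(W)$ the largest logarithmic slope of a constituent of $W$ over $K^\flat$.
\end{conv}

\begin{Lem}\label{lem:non}
Assume that $W$ is not conormal.
\begin{enumerate}
\item Let $K'/K$ be an extension of index $e$ such that $c(W)$ has a non-zero image in $\Omega^1_{F'}\otimes_{F'}\overline{F'}$. This holds in particular if $F'/F$ is finite and separable. Then every constituent of $W$ over $K'$ is non-conormal, of slope $e\,s(W)$.
\item We have $r(W)=s(W)$.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{eq:seq}, the image of $c(W)$ in $\Omega^1_F\otimes_F\bF$ is non-zero, and a finite separable extension of $F$ does not change this space. So (1) follows from Lemma~\ref{lem:bc}(1). Applied to $K_e$, it gives $s_e(W)=e\,s(W)$. By \eqref{eq:ineq}, we get $0\leq s(W)-r(W)\leq1/e$ for all $e$ prime to $p$, which proves (2).
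\end{proof}

\begin{Lem}\label{lem:con}
Assume that $W$ is conormal, and let $K'/K$ have index one. Then every constituent of $W$ over $K'$ has slope $s(W)$. If $F'$ is perfect, every constituent has logarithmic slope $s(W)-1$.
\end{Lem}

\begin{proof}
We may assume that $W$ is non-trivial. Since $\pi$ is a uniformizer of $K'$, the map $h_{K'/K}$ is injective on $N_K$. We apply Lemma~\ref{lem:bc}(1), and then Proposition~\ref{pro:AS}(3).
\end{proof}

\begin{Theo}\label{th:max}
Let $e$ be prime to $p$. Then
\begin{equation}\label{eq:max}
s_e(W)=\max\bigl(e\,r^\flat(W)+1,\ e\,r(W)\bigr).
\end{equation}
More precisely:
\begin{enumerate}
\item if $W$ is conormal over $K_e$, then $s_e(W)=e\,r^\flat(W)+1$, and all the constituents of $W$ over $K^\flat$ have logarithmic slope $r^\flat(W)$;
\item otherwise $s_e(W)=e\,r(W)$.
\end{enumerate}
\end{Theo}

\begin{proof}
The field $K^\flat_e=K^\flat(\pi^{1/e})$ is a residual perfection of $K_e$, and it is tamely ramified of index $e$ over $K^\flat$. The logarithmic slopes of $W$ over $K^\flat_e$ are therefore $e$ times those over $K^\flat$. Now (1) is Lemma~\ref{lem:con} for the extension $K_e^\flat/K_e$, and (2) is Lemma~\ref{lem:non}(2) over $K_e$.

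It remains to see that $s_e(W)$ is always at least as large as both terms of the maximum. The largest slope of $W$ over $K_e^\flat$ is $e\,r^\flat(W)+1$, and it is at most $s_e(W)$ by Lemma~\ref{lem:bc}. The other inequality is part of \eqref{eq:ineq}.
\end{proof}

\begin{cor}\label{cor:types}
We have $r^\flat(W)\leq r(W)$, with equality if and only if $W$ is of type {\rm I}.
\begin{enumerate}
\item If $W$ is of type {\rm I}, then for all $e$ prime to $p$ it is conormal over $K_e$, and $s_e(W)=e\,r(W)+1$. All its constituents over $K^\flat$ have logarithmic slope $r(W)$.
\item If $W$ is of type {\rm II}, then for all large $e$ prime to $p$ it is non-conormal over $K_e$, and $s_e(W)=e\,r(W)$.
\end{enumerate}
\end{cor}

\begin{proof}
The first assertion follows from \eqref{eq:ineq} and \eqref{eq:max} with $e=1$. In type I, the first term of the maximum \eqref{eq:max} is strictly larger than the second for all $e$, so that we are in case (1) of Theorem~\ref{th:max}. In type II, the second term is strictly larger for large $e$, so that we are in case (2).
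\end{proof}

\section{Main results}\label{sec:main}

\subsection{Integrality of the Swan conductor}

\begin{Theo}\label{th:int}
Let $V$ be a representation of $G_K$. Then $\Sw_K(V)$ is an integer. Moreover, $\Sw_K(V_\I)=\Sw_{K^\flat}(V_\I)$ for every residual perfection $K^\flat$ of $K$.
\end{Theo}

\begin{proof}
The equality follows from Corollary~\ref{cor:types}(1). By Proposition~\ref{pro:class}(1), it shows that $\Sw_K(V_\I)\in\ZZ$.

By Corollary~\ref{cor:types}(2), for every large $e$ prime to $p$ we have
\[
e\,\Sw_K(V_\II)=\dt_{K_e}(V_\II).
\]
The right-hand side is an integer by Remark~\ref{rem:saito}. Taking for $e$ two distinct large primes, we obtain $\Sw_K(V_\II)\in\ZZ$.
\end{proof}

\begin{cor}\label{cor:formula}
Let $V$ be a representation of $G_K$, and let $e\geq\dim V$ be prime to $p$. Then
\[
\dt_{K_e}(V)=e\,\Sw_K(V)+\dim V_\I.
\]
\end{cor}

\begin{proof}
By additivity and Corollary~\ref{cor:types}(1), we may assume that $V$ is irreducible of type II. Put $d=\dim V$. The constituents of $V$ are conjugate under $G_K$, so they have the same logarithmic slope $r$. They also have the same slope $s_e$ over $K_e$. Indeed, the conjugates of $K_e$ become equal after an unramified extension, so that the groups $G^a_{K_e}$ are normal in $G_K$.

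Suppose that $s_e\neq er$. By Theorem~\ref{th:max}, all the constituents of $V$ over $K^\flat$ have the logarithmic slope $r^\flat=(s_e-1)/e$. We have $r^\flat<r$ since $V$ is of type II. Both $dr^\flat$ and $dr$ are integers, hence $r-r^\flat\geq1/d$. It follows that $s_e=er^\flat+1\leq er$, and so $s_e=er$ by \eqref{eq:ineq}. This is a contradiction.
\end{proof}

\subsection{Induction from a residually inseparable extension}\label{sec:fierce}

\begin{conv}
In this part we assume that $[F:F^p]=p$. We fix a cyclic extension $M_0=K(y_0)$ of degree $p$. We assume that the minimal polynomial $f$ of $y_0$ lies in $\cO_K[Y]$ and satisfies
\begin{equation}\label{eq:f}
f(Y)\equiv Y^p-b\pmod{\pi^2},\qquad\text{with } b\in\cO_K,\ \bar b\notin F^p.
\end{equation}
\end{conv}

Thus $M_0/K$ has index one, its residue field is $F^{1/p}$, and $\cO_{M_0}=\cO_K[y_0]$. We put $n=v_K(\sigma y_0-y_0)$ for $\sigma\neq1$ in $\Gal(M_0/K)$. This is a positive integer. It does not depend on $\sigma$, since every $\sigma\ne1$ generates the group.

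\begin{nota}
Let $y_1$ be a root of $f(Y)-\pi$. We put
\[
M_1=K(y_1),\qquad R=M_0M_1,\qquad z=y_1-y_0.
\]
\end{nota}

\begin{Lem}\label{lem:twin}
\leavevmode
\begin{enumerate}
\item The extension $M_1/K$ is cyclic of degree $p$ and of index one, and $v_K(\tau y_1-y_1)=n$ for every $\tau\neq1$ in $\Gal(M_1/K)$.
\item For $j=0,1$, the element $z$ is a root of an Eisenstein polynomial of degree $p$ over $\cO_{M_j}$.
\item We have $\td b=0$ in $H_{M_0}$, and $\td b=-[\pi]$ in $H_{M_1}$.
\item The elements $\td y_0$ and $[z]$ form a basis of $H_R$, and $\td y_1=\td y_0+[z]$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The polynomial $f-\pi$ has the irreducible reduction $Y^p-\bar b$. Hence $M_1/K$ has degree $p$ and index one, its residue field is $F^{1/p}$, and $\bar y_1=\bar y_0$. Write
\[
f(Y+\pi^nT)-f(Y)=\pi^{pn}\sum_{m=1}^{p}g_m(Y)\,T^m,
\]
where $g_m\in K[Y]$ has degree less than $p$. At $Y=y_0$ we get
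\begin{equation}\label{eq:split}
\sum_{m=1}^pg_m(y_0)\,T^m=\prod_{\sigma\in\Gal(M_0/K)}\Bigl(T-\frac{\sigma y_0-y_0}{\pi^n}\Bigr).
\end{equation}
So $g_m(y_0)\in\cO_{M_0}$. As $1,y_0,\dots,y_0^{p-1}$ is a basis of $\cO_{M_0}$ over $\cO_K$, this implies $g_m\in\cO_K[Y]$. Therefore the monic polynomial $\sum_m g_m(y_1)T^m$ has the same reduction as \eqref{eq:split}. This reduction has $p$ distinct roots in $F^{1/p}$. By Hensel's lemma, $\sum_m g_m(y_1)T^m$ has $p$ roots $t\in\cO_{M_1}$ with distinct residues, one of them being $0$. The elements $y_1+\pi^nt$ are the roots of $f-\pi$, and (1) follows.

(2) The element $z$ is a root of $f(y_0+Z)-\pi$ and of $f(y_1-Z)$. Up to sign, each of them is monic, reduces to $Z^p$, and has constant term $\pm\pi$.

(3) By \eqref{eq:f}, we have $b\equiv y_0^p$ and $b\equiv y_1^p-\pi$ modulo $\pi^2$. We conclude by \eqref{eq:rules}.

(4) By (2), the field $R=M_0(z)$ has uniformizer $z$ and residue field $F^{1/p}$, and $\bar y_0$ is a $p$-basis of $F^{1/p}$. We conclude by \eqref{eq:seq} and \eqref{eq:rules}.
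\end{proof}

The next proposition replaces the induction formula for conductors.

\begin{Pro}\label{pro:ind}
Let $U$ be a representation of $G_{M_0}$ such that $W=\Ind_{M_0}^KU$ is simple as a $P_K$-module. Put $s=s(W)$, and assume that $c(W)$ is spanned by $\td b$. Then every constituent of $U$ over $R$ is non-conormal, of slope
\[
ps-p(p-1)n.
\]
\end{Pro}

\begin{proof}
For $j=0,1$, let $E_j$ be the completion of $M_j(y_j^{1/p^\infty})$, and put $E'_j=E_j(z)$. By Remark~\ref{rem:roots}, $E_j$ is a residual perfection of $M_j$, hence of $K$. By Lemma~\ref{lem:twin}(2), the extension $E'_j/E_j$ has degree $p$ and index $p$, with uniformizer $z$. In particular, $E'_j$ is a residual perfection of $R$.

We have $E'_0=E_0M_1$ and $E'_1=E_1M_0$. By Lemma~\ref{lem:twin}(1), both extensions $E'_j/E_j$ are thus cyclic, and both satisfy $v_{E'_j}(\sigma z-z)=pn$ for $\sigma\neq1$. So Proposition~\ref{pro:class}(2) applies to them with the same integer $i=pn-1$ and the same function $\psi$.

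\smallskip
{\it The slopes over $E'_1$.} By Lemma~\ref{lem:twin}(3), the image of $\td b$ in $H_{E_1}$ is $-[\pi]\ne0$. By Lemma~\ref{lem:bc}(1), all the constituents of $W$ over $E_1$ have logarithmic slope $s-1$.

Since $E_1M_0$ has degree $p$ over $E_1$, the restriction of $W$ to $G_{E_1}$ is $\Ind_{E'_1}^{E_1}U$. Its kernel is contained in $G_{E'_1}$, which gives $i\leq s-1$. Proposition~\ref{pro:class}(2) then shows that the logarithmic slopes of $U$ over $E'_1$ are at most $\psi(s-1)$, and that
\[
\Sw_{E'_1}(U)=p(s-1)\dim U-(p-1)\,i\dim U=\psi(s-1)\dim U.
\]
Hence they are all equal to $\psi(s-1)$. In other words, every constituent of $U$ over $E'_1$ has slope
\[
s':=\psi(s-1)+1=ps-p(p-1)n.
\]

\smallskip
{\it The slopes over $E'_0$.} By Lemma~\ref{lem:twin}(3), the image of $\td b$ in $H_{E_0}$ is zero. By Lemma~\ref{lem:bc}(2), the group $G_{E_0}^s=G_{E_0,\log}^{s-1}$ acts trivially on $W$. Its subgroup $G_{E'_0,\log}^{\psi(s-1)}=G_{E_0'}^{s'}$ therefore acts trivially on $U\subset W$. Hence every constituent of $U$ over $E'_0$ has slope less than $s'$.

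\smallskip
{\it The slopes over $R$.} Let $U'$ be a constituent of $U$ over $R$. It is non-trivial, since $s'>1$. Lemma~\ref{lem:bc} for $E'_1/R$ gives $s(U')\geq s'$. So the slope of $U'$ drops over $E'_0$, and by Lemma~\ref{lem:bc}(1) the line $c(U')$ lies in the kernel of $h_{E'_0/R}$.

The element $y_0$ is a $p$-th power in $E'_0$, and $z$ is a uniformizer of $E'_0$. By \eqref{eq:rules} and Lemma~\ref{lem:twin}(4), this kernel is spanned by $\td y_0$. Thus $c(U')$ is spanned by $\td y_0$, and $U'$ is not conormal.

Finally, $y_1$ is a $p$-th power in $E'_1$. So the image of $\td y_0=\td y_1-[z]$ in $H_{E'_1}$ is $-[z]\neq0$. By Lemma~\ref{lem:bc}(1), we obtain $s(U')=s'$.
\end{proof}

\subsection{Divisibility of the Swan conductor}

We denote by $\ZZ_{(p)}$ the localization of $\ZZ$ at the prime $p$.

\begin{Pro}\label{pro:div}
Let $W$ be a non-conormal simple $P_K$-module. Then
\[
s(W)\dim W\in p\ZZ_{(p)}.
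\]
\end{Pro}

\begin{proof}
We argue by induction on $\dim W$, for all fields $K$ at once.

Let $K'/K$ be an extension as in Lemma~\ref{lem:non}(1), whose index $e$ is prime to $p$. The constituents $W'$ of $W$ over $K'$ are non-conormal, and
\[
e\,s(W)\dim W=\sum_{W'}s(W')\dim W'.
\]
If $W$ is not simple over $K'$, we conclude by induction. If it is, we may replace $K$ by $K'$. We use this twice.

First, we choose a $p$-basis $(\bar b_j)_{j\in J}$ of $F$. The image of $c(W)$ in $\Omega^1_F\otimes_F\bF$ has a non-zero coordinate on some $d\bar b_{j_0}$. The extension of Remark~\ref{rem:roots} with $J'=J\setminus\{j_0\}$ then satisfies the hypothesis of Lemma~\ref{lem:non}(1). So we may assume that $[F:F^p]=p$.

Next, $W$ factors through the wild inertia group of a finite Galois extension $L/K$. We replace $K$ by the maximal tamely ramified subextension of $L$, which preserves $[F:F^p]$. Now $G=\Gal(L/K)$ is a $p$-group, equal to its wild inertia subgroup, and $W$ is an irreducible representation of $G$.

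Suppose that $\dim W=1$. By Lemma~\ref{lem:non}(2), we have $s(W)=r(W)$, and this is an integer by Proposition~\ref{pro:kato}. If it were prime to $p$, the same proposition would give $r^\flat(W)=r(W)$. Then \eqref{eq:max} would give $s(W)=r(W)+1$, a contradiction.

Suppose now that $\dim W>1$. As $G$ is a $p$-group, we have $W=\Ind_M^KU$, where $M\subset L$ is cyclic of degree $p$ over $K$ and $U$ is an irreducible representation of $\Gal(L/M)$. The extension $M/K$ is not unramified, so there are two cases.

\begin{itemize}
\item {\bf Case where $M/K$ has index $p$.} The residue field of $M$ is $F$, and $U$ is a constituent of $W$ over $M$. By Lemma~\ref{lem:non}(1), $U$ is non-conormal of slope $p\,s(W)$. Hence $s(W)\dim W=s(U)\dim U$, and we conclude by induction.

\item {\bf Case where the residue field of $M$ is $F^{1/p}$.} We have $M=K(y_0)$, where the minimal polynomial $f$ of $y_0$ is congruent to $Y^p-b$ modulo $\pi$, for some $b\in\cO_K$ with $\bar b\notin F^p$. The space $H_K$ has the basis $[\pi]$, $\td b$, and $c(W)\neq N_K$.

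We replace $K$ by $K_e$ and $M$ by $MK_e$, for some $e\geq2$ prime to $p$. The old uniformizer now lies in the square of the maximal ideal. So \eqref{eq:f} holds, and by Lemma~\ref{lem:bc}(1) the line $c(W)$ is spanned by $\td b$. We can thus apply Proposition~\ref{pro:ind} with $M_0=M$. The induction hypothesis, applied to the constituents of $U$ over $R$, gives
\[
\bigl(p\,s(W)-p(p-1)n\bigr)\dim U\in p\ZZ_{(p)}.
\]
As $n$ is an integer and $\dim W=p\dim U$, we obtain $s(W)\dim W\in p\ZZ_{(p)}$.\qedhere
\end{itemize}
\end{proof}

\begin{Theo}\label{th:div}
For every representation $V$ of $G_K$, the integer $\Sw_K(V_\II)$ is divisible by $p$.
\end{Theo}

\begin{proof}
By Corollary~\ref{cor:types}(2), we can choose $e$ prime to $p$ such that every constituent $W$ of $V_\II$ is non-conormal over $K_e$, with $s_e(W)=e\,r(W)$. Proposition~\ref{pro:div} over $K_e$ gives $e\,\Sw_K(V_\II)\in p\ZZ_{(p)}$. Since $\Sw_K(V_\II)$ is an integer by Theorem~\ref{th:int}, the result follows.
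\end{proof}

\begin{rem}
Theorems~\ref{th:int} and~\ref{th:div} also hold for a continuous representation over a finite extension of $\QQ_\ell$, with $\ell\neq p$. Indeed, $P_K$ then acts through a finite $p$-group, and reducing a stable lattice changes neither the slopes nor their multiplicities.
\end{rem}

\section{Applications and examples}\label{sec:app}

\subsection{Conductors prime to $p$}

An extension of index one can lower a Swan conductor, as happens in Example~\ref{ex:intro} when $p\mid n$ and one adjoins $b^{1/p}$. For irreducible representations, the divisibility theorem gives a numerical condition that rules this out.

\begin{cor}
Let $V$ be an irreducible representation of $G_K$ with $p\nmid\Sw_K(V)$. Then $\dt_K(V)=\Sw_K(V)+\dim V$, and $\Sw_{K'}(V)=\Sw_K(V)$ for every extension $K'/K$ of index one.
\end{cor}

\begin{proof}
By Theorem~\ref{th:div} we have $V=V_\I$, which gives the first equality. Let $W$ be a constituent of $V$, put $r=r(W)$, and let $W'$ be a constituent of $W$ over $K'$. By Corollary~\ref{cor:types}(1) and Lemma~\ref{lem:con}, we have $s(W')=r+1$, hence $r(W')\geq r$. On the other hand, \eqref{eq:ineq} and Lemma~\ref{lem:bc} give
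\[
e\,r(W')\leq s_e(W')\leq s_e(W)=er+1
\]
for all $e$ prime to $p$. Hence $r(W')=r$.
\end{proof}

\begin{cor}
Let $L/K$ be a finite Galois extension whose ramification index is prime to $p$. Then $p$ divides $\Sw_K(V)$ for every representation $V$ of $\Gal(L/K)$.
\end{cor}

\begin{proof}
Passing to the maximal tamely ramified subextension multiplies the integer $\Sw_K(V)$ by a number prime to $p$. So we may assume that $L/K$ has index one. The two filtrations of $\Gal(L/K)$ then coincide (see \cite[Introduction]{Sai20}). Thus every non-trivial constituent $W$ of $V$ satisfies $s(W)=r(W)$, and is of type II. We get $\Sw_K(V)=\Sw_K(V_\II)$, and we apply Theorem~\ref{th:div}.
\end{proof}

\subsection{The Swan module}

The classical Swan conductor is represented by a projective module \cite[Chapter 19]{Ser77}. The usual argument now extends this to all residue fields.

\begin{cor}
Let $L/K$ be a finite Galois extension with group $G$, and let $\ell\ne p$ be a prime. There is a finitely generated projective $\ZZ_\ell[G]$-module $Q$, unique up to isomorphism, such that
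\[
\Sw_K(V)=\dim\Hom_{\ZZ_\ell[G]}(Q,V)
\]
for every representation $V$ of $G$ over $\overline{\FF}_\ell$ or $\overline{\QQ}_\ell$.
\end{cor}

\begin{proof}
For $a>0$, the groups $G^a_{\log}$ and $G^{a+}_{\log}$ are $p$-groups, so the associated permutation modules are projective. Consider the finite sum
\[
x=\sum_{a>0}a\,\bigl([\ZZ_\ell[G/G^{a+}_{\log}]]-[\ZZ_\ell[G/G^a_{\log}]]\bigr)\in K_0(\ZZ_\ell[G])\otimes\QQ.
\]
For the pairing defined by $\dim\Hom$, we have
\[
\langle x,V\rangle=\sum_{a>0} a\,\bigl(\dim V^{G^{a+}_{\log}}-\dim V^{G^a_{\log}}\bigr)=\Sw_K(V).
\]
Write $x=\sum_Sm_S[Q_S]$, where $Q_S$ runs over the projective covers of the simple $\FF_\ell[G]$-modules $S$. Since finite division rings are commutative, $S\otimes\overline{\FF}_\ell$ is multiplicity free. If $\overline S$ is one of its simple summands, we get $m_S=\langle x,\overline S\rangle=\Sw_K(\overline S)$. By Theorem~\ref{th:int}, this is a non-negative integer. So $Q=\bigoplus_SQ_S^{m_S}$ has the required property, and the same computation proves uniqueness.
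\end{proof}

\subsection{Optimality}

Let $k$ be algebraically closed of characteristic $p$. We take $K=k(b)(\!(\pi)\!)$ and $K^\flat=k(b^{1/p^\infty})(\!(\pi)\!)$.

\begin{exam}\label{ex:tame}
The bound $e\geq\dim V$ of Corollary~\ref{cor:formula} cannot be lowered. Let $d\geq2$ be prime to $p$, put $\varpi=\pi^{1/d}$, and let $n>2$ be a multiple of $p$. Let $\chi$ be the character of $G_{K_d}$ attached to
\[
y^p-y=b\varpi^{-n}+\varpi^{1-n},
\]
and put $V=\Ind_{K_d}^K\chi$. The Swan conductor of $\chi$ is $n$. Over $K^\flat_d$, the first term can be replaced by $b^{1/p}\varpi^{-n/p}$, and the conductor becomes $n-1$. The same holds for the conjugates of $\chi$. So every constituent $W$ of $V$ has $r(W)=n/d$ and $r^\flat(W)=(n-1)/d$. It is of type II, and \eqref{eq:max} gives
\[
s_e(W)-e\,r(W)=\max\Bigl(1-\frac ed,\ 0\Bigr).
\]
This is positive for all $e<d=\dim V$.
\end{exam}

\begin{exam}\label{ex:wild}
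For every power $q$ of $p$, there is an irreducible representation of type II and dimension $q$ whose Swan conductor is not divisible by $p^2$. Choose a Galois extension $k(\!(\varpi)\!)/k(\!(\pi)\!)$ of degree $q$, and let $a\geq0$ bound its classical upper jumps. Put $M=k(b)(\!(\varpi)\!)$, and choose $n$ prime to $p$ with $(p-1)n>q(a+1)$. Let $\chi$ be the character of $G_M$ attached to $y^p-y=b\varpi^{-pn}$, and put $V=\Ind_M^K\chi$.

Let $W$ be a constituent of $V$. The conjugates of $\chi$ have slope $pn$, so $s(W)\geq pn/q$ by Lemma~\ref{lem:bc}. Over $MK^\flat$ they have Swan conductor $n$, and the classical Herbrand function gives $r^\flat(W)\leq n/q+a$. Hence $s(W)>r^\flat(W)+1$, and $W$ is not conormal by Lemma~\ref{lem:con}. Lemma~\ref{lem:non} then gives $r(W)=s(W)=pn/q$. So $V$ is of type II and
\[
\Sw_K(V)=pn.
\]
A subrepresentation of dimension $m$ has Swan conductor $mpn/q$, so $q$ divides $m$ by Theorem~\ref{th:div}. Therefore $V$ is irreducible.
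\end{exam}

\end{document}
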